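\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Kr}{{\rm K}}
\newcommand{\Gr}{{\rm G}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\RG}{{\rm R}\Gamma}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
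\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Euler characteristics of tame covers]{Euler characteristics of tame covers.\\ The localization conjecture.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the Localization Conjecture of Chinburg, Pappas and Taylor on the Galois structure of the coherent cohomology of tame covers over $\Z$. Its first part is true for all finite groups and in all dimensions: after multiplication by an explicit integer depending only on the dimension, the Euler characteristic in $\Cl(\Z[G])$ is determined by the formal neighbourhood of the ramification locus. Its second part, which predicts that the class is supported on the ramified primes, is false.
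\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, the class group of $\Z[G]$ is the finite abelian group
\[
\Cl(\Z[G])=\Kr_0(\Z[G])/\Z\cdot[\Z[G]].
\]
Suppose that $G$ acts on a projective scheme $X$ over $\Z$, and let $X'$ be the closed set of points with non-trivial inertia group. The action is \emph{tame} if no inertia group has order divisible by the residue characteristic. The fixed scheme of an element of prime order $l$ is then proper over $\Z$ and has no point of characteristic $l$, so $X'$ lies over finitely many primes. For a coherent $G$-sheaf $\F$, the complex $\RG(X,\F)$ is perfect over $\Z[G]$ by [C], and so has a class
\[
\chi(X,\F)\in\Cl(\Z[G]).
\]
For the ring of integers of a tame extension of number fields this class was determined by Taylor [T1], as conjectured by Fr\"ohlich. Extending that theory to higher dimensions is a principal motive for the work of Chinburg, Pappas and Taylor on $\mathrm{SK}_1$ of $p$-adic group rings [CPT3], which is used in their adelic Riemann--Roch theorem for arithmetic surfaces [CPT2]. This paper concerns the form which they predicted for the general answer.

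Unless otherwise stated we assume:
\medskip

\textbf{Standing Hypotheses.}

(i) $X$ is projective over $\Z$, with fibres of dimension at most $d$;

(ii) $G$ acts tamely on $X$;

(iii) $\F$ is a coherent $G$-sheaf on $X$.
\medskip

We make no assumption of flatness or regularity, and $X'$ may be empty or may meet the fibres over primes dividing $\#G$. Write $\widehat X$ for the formal completion of $X$ along $X'$. The following is Conjecture 1.1 of [CPT1], where $X$ is flat and $\F$ is locally free.
\medskip

\noindent\textbf{Localization Conjecture.} \emph{There are integers $N$, depending only on $\dim X$, and $\delta$, depending only on $\#G$, such that for $m=\gcd(N,\#G)^\delta$:}

(a) (Input localization) \emph{$m\cdot\chi(X,\F)$ depends only on $(\widehat X,\F|_{\widehat X})$;}

(b) (Output localization) \emph{$m\cdot\chi(X,\F)$ is the class of a projective ideal of $\Z[G]$ whose index is divisible only by primes in the image of $X'$.}
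\medskip

In [CPT1] part (a) is proved when $G$ is abelian, $X$ is normal, $X/G$ is regular and the ramification avoids the primes dividing $\#G$. Under the same conditions (b) is proved there with an extra factor $2(\#G)^{\dim X}$. Pappas treated free actions of groups with abelian Sylow subgroups in [P1], [P2]. For arbitrary $G$ and $d=1$ he proved in [P3] the case of free actions and, under further conditions on $X$ and $X/G$, a weaker form of (a), in which $\widehat X$ is replaced by the schemes $X\otimes\Z_q$ for the ramified primes $q$.

Let $k_i$ be the odd part of the exponent of the finite group $\Kr_{2i}(\Z)$, and put
\[
N(d)=2\,k_1k_2\cdots k_d .
\]
The odd prime factors of $N(d)$ are irregular, and $N(d)=2$ for $d\le5$ (see [W, VI.10] and [DEKM]). Our first result is:

\begin{theorem}\label{A}
Let $(X_1,\F_1)$ and $(X_2,\F_2)$ satisfy the Standing Hypotheses. Suppose that there is a $G$-isomorphism $\widehat X_1\cong\widehat X_2$ under which the completions of $\F_1$ and $\F_2$ are isomorphic $G$-sheaves. Then
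\[
N(d)\cdot\big(\chi(X_1,\F_1)-\chi(X_2,\F_2)\big)=0 .
\]
The order of the difference is divisible only by primes dividing $\#G$, and it is odd if the Sylow $2$-subgroups of $G$ have no irreducible symplectic character. In particular part (a) of the conjecture is true.
\end{theorem}

The theorem is deduced from a fixed point formula for $p$-groups. Let $G$ be a $p$-group, let $K$ be a sufficiently large $p$-power cyclotomic field and put $\Delta=\Gal(K/\Q)$. Let $I$ be the group of virtual characters of $G$ of degree zero, and let $I_j\subset I$ be the subgroup generated by the characters
\[
\Ind_H^G\big(\psi^k(\psi-1)^j\big),\qquad H\subset G,\quad \psi\in\Hom(H,K^\times),\quad k\in\Z .
\]
It has finite index in $I$. Write $\Div$ for the group of divisors of $K$ prime to $p$. In Section \ref{s3} we define a ray class group $C$ of $K$ of modulus $p^\infty$, in which $\chi(X,\F)$ is represented, in the manner of Fr\"ohlich, by a $\Delta$-homomorphism $I\to C$. The localization theorem of equivariant $\Kr$-theory gives a homomorphism $\theta:I\to\Div\otimes\Q$ which depends only on $(\widehat X,\F|_{\widehat X})$.

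\begin{theorem}\label{B}
For a $p$-group $G$, the class $\chi(X,\F)$ has a canonical representative $\rho:I\to C$. For all $a\in I_{d+2}$ we have $\theta(a)\in\Div$ and
\[
\rho(a)=[\theta(a)] .
\]
If $p\nmid N(d)$, then $\rho$ is the only $\Delta$-homomorphism satisfying this formula, and it determines the $p$-primary part of $\chi(X,\F)$.
\end{theorem}

On the whole of $I$ the divisors $\theta(a)$ have denominators, and dividing a class by $p$ can take it out of the subgroup generated by the ramified primes. This suggests that (b) may fail, and it does. For a prime $q\nmid\#G$, let $\Cl_q\subset\Cl(\Z[G])$ be the subgroup generated by the classes of finite $G$-modules of $q$-power order. It contains the class of every projective ideal of $q$-power index.

\begin{theorem}\label{C}
Let $p\ge5$ be a prime, let $G=\Z/p^2\Z$, and let $D\ge24$. There are a prime $q\neq p$ and a normal scheme $X$ of dimension $D$, projective and flat over $\Z$, with a tame action of $G$, such that $X'$ lies in the fibre over $q$ and the image of $\chi(X,\O_X)$ in $\Cl(\Z[G])/\Cl_q$ has order divisible by $p$.
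\end{theorem}

Given $D$ and $N$ we may take $p\nmid N$, so that $m=1$. Hence:

\begin{corollary}
Part (b) of the conjecture is false in every dimension $\ge24$, even for cyclic groups and $\F=\O_X$.
\end{corollary}

The number $24$ comes from the construction. We do not determine the least dimension in which (b) fails.

The key to Theorem \ref{B} is that $\RG(X,\F)$ has a preferred basis at $p$, over an unramified extension of $\Z_p$, well defined up to units of the coefficient ring and elements of $G$. This is proved in the Appendix, where the cyclotomic trace plays the part taken by the group logarithm in [CPT3]. The argument is an analogue of the factorization of the index of a free action through an assembly map in topology (compare [DWW]). The use of localization follows Thomason [Th], and the reduction to Sylow subgroups in Section \ref{s4} follows [P1], [P3]. The appearance of unramified extensions of cyclotomic fields, and through them of $\Kr_{2i}(\Z)$, goes back to [P2]. Theorem \ref{C} is proved in Section \ref{s5}, independently of Sections \ref{s3} and \ref{s4}.

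\section{General results on localization}\label{s2}

Let $R$ be the ring of integers of a number field, and let $G$ act on a projective $R$-scheme $X$. We write $\Gr_i(G,X)$ for the $\Kr$-groups of coherent $G$-sheaves. Let $Z\supset X'$ be a closed $G$-stable subset with inclusion $\iota$, and put $U=X\setminus Z$. In this section $\widehat X$ is the completion along $Z$.

Let $\mathcal Q$ be the quotient of the category of coherent $G$-sheaves on $\widehat X$ by the subcategory of sheaves killed by a power of the ideal of $Z$. Quillen's localization and d\'evissage theorems give exact sequences
\begin{equation}\label{loc}
\begin{gathered}
\Gr_1(G,U)\to\Gr_0(G,Z)\xrightarrow{\iota_*}\Gr_0(G,X)\to\Gr_0(G,U)\to0,\\
\Kr_1(\mathcal Q)\to\Gr_0(G,Z)\to\Gr_0(G,\widehat X)\to\Kr_0(\mathcal Q)\to0,
\end{gathered}
\end{equation}
and completion maps the first to the second. An $R[G]$-lattice acts on all these groups by tensor product.

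\begin{lemma}\label{nil}
Let $L$ be an $R[G]$-lattice and put $e=[L]-\operatorname{rank}L$. Then some power of $e$ kills $\Gr_i(G,U)$ and $\Kr_i(\mathcal Q)$ for all $i$.
\end{lemma}

\begin{proof}
Since $U\to U/G$ is a torsor, the Grothendieck ring $\Kr_0(G,U)$ of $G$-vector bundles is $\Kr_0(U/G)$. As $U/G$ is quasi-projective over $\Z$, classes of rank zero in this ring are nilpotent [FL, V.3]. The ring acts on $\Gr_i(G,U)$, and it suffices to show that it acts on $\Kr_i(\mathcal Q)$.

Extend a $G$-vector bundle $\E$ on $U$ to a coherent $G$-sheaf on $X$, and tensor with its completion. The higher $\mathrm{Tor}$ sheaves are killed by a power of the ideal of $Z$, so we obtain an exact endofunctor of $\mathcal Q$. For the same reason it is independent of the extension and is exact in $\E$. The additivity theorem now gives the action.
\end{proof}

The operator $\varepsilon=1-[R[G]]/\#G$ is idempotent. By the lemma it vanishes on $\Gr_i(G,U)_\Q$ and $\Kr_i(\mathcal Q)_\Q$, where the subscript denotes $\otimes\,\Q$. Hence:

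\begin{corollary}\label{conc}
The maps $\varepsilon\Gr_0(G,Z)_\Q\to\varepsilon\Gr_0(G,X)_\Q\to\varepsilon\Gr_0(G,\widehat X)_\Q$ are bijective.
\end{corollary}

\begin{corollary}\label{pair}
Under the hypotheses of Theorem \ref{A}, for $e$ as in Lemma \ref{nil} with $R=\Z$, some power of $e$ kills $\chi(X_1,\F_1)-\chi(X_2,\F_2)$.
\end{corollary}

\begin{proof}
Identify $X_1'$ with $X_2'$ and call it $Z$. For $s$ large we have $e^s[\F_i]=\iota_*(y_i)$ with $y_i\in\Gr_0(G,Z)$. The class $y_1-y_2$ vanishes in $\Gr_0(G,\widehat X)$, so it comes from $\Kr_1(\mathcal Q)$ and is killed by $e^s$. Therefore
\[
e^{2s}\chi(X_1,\F_1)=\chi(Z,e^sy_1)=\chi(Z,e^sy_2)=e^{2s}\chi(X_2,\F_2).\qedhere
\]
\end{proof}

\section{$p$-groups}\label{s3}

In this section $G$ is a $p$-group, so that $X'$ does not meet the fibre over $p$. We fix $n$ with $p^n\ge4$ and $p^n\ge\exp(G)^{d+1}$, and put $K=\Q(\mu_{p^n})$. The element $\sigma_c\in\Delta$ raises roots of unity to the power $c$. We write $R_G$ for the character ring, and $R$ denotes $\Z$ or $\O_K$.

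\subsection{Based modules}
Let $W$ run through the valuation rings of the finite unramified extensions of $\Q_p$ in a fixed algebraic closure. Then $R_W=R\otimes W$ is a complete discrete valuation ring, and $R_W[G]$ is local. Put
\[
\Wh(R)=\varinjlim_W\ \Kr_1(R_W[G])/\langle R_W^\times,G\rangle .
\]
A \emph{based module} is a pair $(M,b)$, where $M$ is a finitely generated projective $R[G]$-module and $b$ is an $R_W[G]$-basis of $M\otimes W$ for some $W$. Two bases are identified if their transition matrix is trivial in $\Wh(R)$. Let $\B(R[G])$ be the Grothendieck group of based modules under direct sum. As for any relative $\Kr_0$, we have an exact sequence
\begin{equation}\label{seqB}
\Kr_1(R[G])\to\Wh(R)\to\B(R[G])\to\Kr_0(R[G])\to0 .
\end{equation}

Based modules can be extended from $\Z$ to $\O_K$. They can be restricted to a subgroup, by multiplying the basis by coset representatives. For $R=\O_K$ a linear character $\psi$ acts by $\psi\cdot(M,b)=(M\otimes\psi^{-1},b\otimes1)$, and we let it act on sheaves by $\otimes\,\psi^{-1}$ as well. Finally, a finite $R[G]$-module $D$ of order prime to $p$ is a quotient $M/M'$ of projective modules, and it has the class $[D]=(M,b)-(M',b)$.

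The following is proved in the Appendix.

\begin{theorem}\label{basis}
For each projective $R$-scheme $X$ with a tame action of $G$, the Euler characteristic lifts to a homomorphism
\[
\chi^b:\Gr_0(G,X)\to\B(R[G]).
\]
These homomorphisms commute with extension from $\Z$ to $\O_K$, with restriction to subgroups and, for $R=\O_K$, with the action of linear characters. If the support of $\F$ does not meet the fibre over $p$, then $\chi^b(\F)=\sum_i(-1)^i[H^i(X,\F)]$.
\end{theorem}

\subsection{The Fr\"ohlich map}
Let $K_p^{\rm ur}$ be the union of the fields $K\otimes W$. The group $K^\times$ embeds in $\Div\times(K_p^{\rm ur})^\times$, by means of the part of the divisor prime to $p$ and the inclusion. We define
\[
C=\big((\Div\times(K_p^{\rm ur})^\times)/K^\times\big)\otimes\Z_{(p)} ,
\]
with $\Delta$ acting through $K$. For $\fb\in\Div$ we write $[\fb]$ for the class of $(\fb,1)$.

Let $(M,b)$ be a based module. By Swan's theorem $M$ is locally free. Choose a basis $m$ of $M\otimes\Q$, and a basis $m_v$ of the completion of $M$ at each prime $v\nmid p$ of $R$. Write $m=A_vm_v$ and $m=A_pb$. For $a\in I$, the divisors of the determinants $\Det(A_v)(a)$, together with $\Det(A_p)(a)$, define an element $\rho(M,b)(a)$ of $C$.

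This element is independent of $m$ and the $m_v$. It is unchanged when $b$ is altered by a unit of $R_W$, because $a$ has degree zero. It is unchanged when $b$ is altered by an element of $G$, because roots of unity in $K$ have trivial divisor. We obtain
\[
\rho:\B(R[G])\to\Hom(I,C).
\]
For $R=\Z$ the homomorphism $\rho(x)$ is $\Delta$-equivariant, and it is unchanged by extension to $\O_K$.

For a finite $\O_K[G]$-module $D$ of order prime to $p$ and an irreducible character $\varphi$, let $\dv(D)(\varphi)\in\Div$ be the divisor whose coefficient at $\fq$ is the multiplicity of $\varphi\bmod\fq$ among the composition factors of $D_\fq$. Extend this linearly to $R_G$. The standard formulas for determinants give
\begin{equation}\label{form}
\begin{gathered}
\rho(\Res x)(a)=\rho(x)(\Ind a),\qquad \rho(\psi x)(a)=\rho(x)(\psi a),\\
\rho([D])(a)=[\dv(D)(a)] .
\end{gathered}
\end{equation}
The first two formulas also hold with $\dv$ in place of $\rho$.

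\begin{lemma}\label{detect}
Let $x\in\B(\Z[G])$ satisfy $\rho(x)=0$. Then the $p$-primary part of the image of $x$ in $\Cl(\Z[G])$ is killed by $2$. It is zero if $G$ has no irreducible symplectic character, and in particular if $p$ is odd.
\end{lemma}

\begin{proof}
We use two classical results. Let $J$ be the group of finite id\`eles of $K$. By [F, Ch.~I],
\[
\Cl(\Z[G])\cong\frac{\Hom_\Delta(R_G,J)}{\Hom^+_\Delta(R_G,K^\times)\cdot\prod_l\Det(\Z_l[G]^\times)},
\]
where $\Hom^+$ consists of the maps with totally positive values on irreducible symplectic characters. For $l\ne p$ the group $\Det(\Z_l[G]^\times)$ consists of all the $\Delta$-homomorphisms into the units at $l$. Secondly, by Taylor's fixed point theorem [T2, Ch.~8], the elements of $\Det(W[G]^\times)$ fixed by the automorphisms of $W$ form the group $\Det(\Z_p[G]^\times)$.

Using $\Z_p[G]$-bases at $p$ we obtain $f\in\Hom_\Delta(R_G,J)$ representing the class of $x$. Since $\Cl(\Z)=0$, we may rescale the bases so that $f$ is $1$ on the trivial character. Then $\rho(x)$ is given by $f\cdot\Det(z)$ for some $z\in W[G]^\times$, which we may take to have augmentation $1$.

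As $\rho(x)=0$, there are an integer $s$ prime to $p$ and a homomorphism $u:I\to K^\times$ such that $(f\cdot\Det(z))^s$ agrees with $u$ at $p$, and has the same divisor as $u$ away from $p$. The first condition determines $u$, so $u$ is $\Delta$-equivariant. Extend $u$ by $1$ on the trivial character. The same condition shows that $\Det(z^s)$ takes values in $K\otimes\Q_p$, so it lies in $\Det(\Z_p[G]^\times)$. Hence $f^s$ and $u$ represent the same class. Now $u^2\in\Hom^+$, and $u\in\Hom^+$ if there is no irreducible symplectic character.
\end{proof}

\subsection{The filtration}

\begin{lemma}\label{filt}
We have $I_1=I$. The group $I_j/I_{j+1}$ is killed by $\exp(G)$, and $\sigma_c$ acts on it as multiplication by $c^j$.
\end{lemma}

\begin{proof}
Every irreducible character of $G$ is induced from a linear character. For the first statement it is therefore enough to show that $\Ind_H^G1-(G:H)\in I_1$. If $H\ne G$, choose a subgroup $H_1$ in which $H$ is normal of index $p$. Then
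\[
\Ind_H^G1-(G:H)=\Ind_{H_1}^G\sum_\psi(\psi-1)+p\big(\Ind_{H_1}^G1-(G:H_1)\big),
\]
where $\psi$ runs over the characters of $H_1/H$, and we conclude by induction on the index. The other statements follow from the congruence $\psi^c-1\equiv c(\psi-1)$ modulo $(\psi-1)^2\Z[\psi]$.
\end{proof}

\subsection{The fixed point formula}
Let $(X,\F)$ satisfy the Standing Hypotheses, and put $\rho_\F=\rho(\chi^b(\F))$. This is the representative in Theorem \ref{B}. In this subsection we extend $X$ and $\F$ to $\O_K$ without changing notation; this does not change $\rho_\F$.

Let $Z\supset X'$ be a closed $G$-stable set lying over finitely many primes different from $p$. The cohomology groups of a sheaf on $Z$ are finite of order prime to $p$, so taking $\dv$ of their alternating sum gives a map
\[
\dv:\Gr_0(G,Z)\to\Hom(R_G,\Div).
\]
By Corollary \ref{conc} there is a unique $w\in\varepsilon\Gr_0(G,Z)_\Q$ with $\iota_*w=\varepsilon[\F]$. We define
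\[
\theta(a)=\dv(w)(a)\in\Div\otimes\Q\qquad(a\in I).
\]
This is independent of $Z$. Taking $Z=X'$, Corollary \ref{conc} shows that $\theta$ depends only on $(\widehat X,\F|_{\widehat X})$. The operator $\varepsilon$ for $G$ restricts to the one for a subgroup $H$, so $\theta(\Ind_H^Ga)$ is the value at $a$ of the corresponding homomorphism for $H$. Note also that $\dv(\varepsilon y)(a)=\dv(y)(a)$ for $a\in I$, because $a$ annihilates the regular character.

\begin{lemma}\label{move}
For a linear character $\psi$ of $G$, the class $(\psi-1)^{d+1}[\F]$ is a combination of classes of sheaves whose supports do not meet the fibre over $p$.
\end{lemma}

\begin{proof}
It suffices to show that $\psi-1$ lowers the dimension of the intersection of the support with that fibre. The generic points of this intersection lie in the locus where $G$ acts freely. Their images in $X/G$ have an open neighbourhood on which the line bundle defined by $\psi$ is trivial. Over this neighbourhood $\F\otimes\psi^{-1}\cong\F$. By localization on the support of $\F$, the difference of the two classes is a combination of sheaves supported on the part of $\operatorname{Supp}\F$ not lying over the neighbourhood.
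\end{proof}

\begin{proposition}\label{fpf}
For $a\in I_{d+2}$ we have $\theta(a)\in\Div$ and $\rho_\F(a)=[\theta(a)]$.
\end{proposition}

\begin{proof}
Both sides are compatible with restriction. We may therefore assume that $a=\psi^kt^{d+2}$, where $\psi$ is a linear character of $G$ and $t=\psi-1$.

A closed subset of $X$ which misses the fibre over $p$ lies over finitely many primes. So by Lemma \ref{move} we can choose $Z$ such that $t^{d+1}[\F]=\iota_*y$ with $y\in\Gr_0(G,Z)$. By Theorem \ref{basis} and (\ref{form}),
\[
\rho_\F(a)=\rho\big(\chi^b(\iota_*y)\big)(\psi^kt)=[\dv(y)(\psi^kt)] .
\]
On the other hand, $\varepsilon y$ and $t^{d+1}w$ lie in $\varepsilon\Gr_0(G,Z)_\Q$ and have the same image on $X$, so they are equal. Hence
\[
\dv(y)(\psi^kt)=\dv(t^{d+1}w)(\psi^kt)=\theta(a).\qedhere
\]
\end{proof}

\subsection{Torsion in $C$}

\begin{lemma}\label{kummer}
There is a $\Delta$-equivariant injection $C[p^n]\to\Hom(\Cl(K),\mu_{p^n})$.
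\end{lemma}

\begin{proof}
An element of $C[p^n]$ is represented by a pair $(\fb,\beta)$ whose $p^n$-th power is an element $u\in K^\times$, and $u$ is well defined modulo $p^n$-th powers. The valuations of $u$ away from $p$ are divisible by $p^n$, and $u=\beta^{p^n}$ in an unramified extension of $K\otimes\Q_p$. So $K(u^{1/p^n})/K$ is unramified. Kummer theory and the Artin map then give a homomorphism $\Cl(K)\to\mu_{p^n}$.

If this homomorphism is trivial, then $u=u_1^{p^n}$ with $u_1\in K^\times$, and $(\fb,\beta)$ is the product of $u_1$ and a $p^n$-th root of unity. Such a root lies in $K$, so the element of $C$ is zero.
\end{proof}

\begin{proposition}\label{bound}
The group $\Hom_\Delta(I/I_{d+2},C)$ is zero if $p=2$. If $p$ is odd, it is killed by $k_1\cdots k_d$.
\end{proposition}

\begin{proof}
By Lemma \ref{filt} and the choice of $n$, these homomorphisms take values in $C[p^n]$. For $p=2$ the class number of $K$ is odd, so $C[p^n]=0$.

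Let $p$ be odd. Write $C^{(j)}$ for the subgroup of $C[p^n]$ on which every $\sigma_c$ acts as $c^j$. By Lemma \ref{kummer} it embeds in the dual of the group of coinvariants $(\Cl(K)\otimes\mu_{p^n}^{\otimes(j-1)})_\Delta$. We identify this group as in [K]. There is a single prime of $K$ above $p$ and it is principal, so
\[
\Cl(K)\otimes\mu_{p^n}^{\otimes(j-1)}=H^2(\O_K[1/p],\mu_{p^n}^{\otimes j}).
\]
Since $\Z[1/p]$ has $p$-cohomological dimension $2$, corestriction identifies the coinvariants with $H^2(\Z[1/p],\mu_{p^n}^{\otimes j})$. This group is zero for $j=1$. For $j\ge2$ it is a quotient of $\Kr_{2j-2}(\Z)$, by Dwyer and Friedlander [DF]. So $C^{(1)}=0$, and $k_{j-1}$ kills $C^{(j)}$ for $j\geq 2$.

A $\Delta$-homomorphism which kills $I_{j+1}$ maps $I_j$ into $C^{(j)}$, by Lemma \ref{filt}. Descending induction from $j=d+1$ to $j=1$ gives the result.
\end{proof}

\noindent\textit{Proof of Theorem \ref{B}.} The formula is Proposition \ref{fpf}. If $p\nmid N(d)$, then $p$ is odd and $\Hom_\Delta(I/I_{d+2},C)=0$ by Proposition \ref{bound}. This gives uniqueness, and the last assertion follows from Lemma \ref{detect}. \qed

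\begin{corollary}\label{pgp}
Assume the hypotheses of Theorem \ref{A}, with $G$ a $p$-group. Then $N(d)$ kills the $p$-primary part of $\chi(X_1,\F_1)-\chi(X_2,\F_2)$. If $p=2$ and $G$ has no irreducible symplectic character, that part is zero.
\end{corollary}

\begin{proof}
The two pairs have the same $\theta$. By Proposition \ref{fpf}, the difference $\rho_{\F_1}-\rho_{\F_2}$ therefore kills $I_{d+2}$. Put $x=\chi^b(\F_1)-\chi^b(\F_2)$. By Proposition \ref{bound} we have $\rho(x)=0$ if $p=2$, and $\rho(k_1\cdots k_d\,x)=0$ if $p$ is odd. Now apply Lemma \ref{detect}.
\end{proof}

\section{Arbitrary finite groups}\label{s4}

\noindent\textit{Proof of Theorem \ref{A}.} Fix a prime $p$, and let $x$ be the $p$-primary part of $\chi(X_1,\F_1)-\chi(X_2,\F_2)$. Let $P$ be a Sylow $p$-subgroup of $G$, of index $s$, and put $e=[\Z[G/P]]-s$.

By Corollary \ref{pair}, $e$ is nilpotent on the $\Z[e]$-module generated by $x$. This module is a finite $p$-group and $p\nmid s$, so $s+e$ acts bijectively on it. Since
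\[
(s+e)x=\Ind_P^G\Res_P^Gx ,
\]
the order of $x$ divides the order of $\Res_P^Gx$.

If $p\nmid\#G$, then $\Res_P^Gx\in\Cl(\Z)=0$. In general, the given isomorphism of formal schemes identifies the loci where $P$ does not act freely, and the completions along them. So Corollary \ref{pgp} applies to $\Res_P^Gx$, and this proves the assertions about the order.

To obtain (a) in its stated form, take $N=N(\dim X-1)$. Choose $\delta$ so that $l^\delta$ kills the $l$-primary part of $\Cl(\Z[G])$, for each prime $l$ and each of the finitely many groups $G$ of the given order. \qed

\section{Cyclic groups of order $p^2$}\label{s5}

In this section $p\ge5$, the group $G=\langle g\rangle$ has order $p^2$, and $\tau=g^p$. We put $K=\Q(\zeta)$ with $\zeta$ a primitive $p^2$-th root of unity, $k=\Q(\zeta^p)$, $\Delta=\Gal(K/\Q)$ and $\Nm=\Nm_{K/k}$. Let $\psi(g)=\zeta$, so that $R_G=\Z[\psi]/(\psi^{p^2}-1)$, and let $\reg$ be the regular character. We write $\omega$ for the Teichm\"uller character.

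We shall define a homomorphism $\lambda:\Cl(\Z[G])\to\bF_p$ and choose $q$ with $\lambda(\Cl_q)=0$. On an auxiliary $G$-scheme, which is not tame, we construct a virtual sheaf whose Euler characteristic is not killed by $\lambda$. We then show that it can be moved off the fixed locus, except over $q$.

\subsection{A homomorphism on the class group}
The $p$-primary part of $(\O_k/p)^\times$ has a non-zero $\omega^3$-eigenspace, since $3\le p-2$. The global units contribute nothing to it, because each is the product of a root of unity and a real unit. So the ray class group of $k$ modulo $p$ has a non-zero homomorphism $\eta$ to $\bF_p$ with
\[
\eta(\sigma_c\fb)=c^3\eta(\fb).
\]

Let $D$ be a finite $G$-module of order prime to $p$. Its components at $\psi$ and $\psi^p$ are modules over $\O_K$ and $\O_k$, with $g$ acting as $\zeta$ and $\zeta^p$. Let $\fb_2$ and $\fb_1$ be their order ideals, and put
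\[
\lambda(D)=\eta(\Nm\fb_2)-\eta(\fb_1).
\]
The group $\Cl(\Z[G])=\operatorname{Pic}(\Z[G])$ is the Grothendieck group of such modules, modulo the classes of the modules $\Z[G]/(f(g))$, where $f\in\Z[x]$ and $f(g)$ is a unit at $p$. Now $\prod_{i=0}^{p-1}f(\zeta^{pi}x)=f_1(x^p)$ with $f_1\in\Z[x]$ and $f_1\equiv f\bmod p$. Hence $\Nm f(\zeta)\equiv f(\zeta^p)\bmod p$, and $\lambda$ is well defined on $\Cl(\Z[G])$. (This congruence is classical in the study of these class groups; compare [KM].)

For a prime $\fa\nmid p$ of $K$ of degree one and $r\in R_G$, write $\fa\otimes r$ for the virtual module $(\O_K/\fa)\otimes r$. If $p\nmid m$, then $\fa\otimes\psi^m$ has $\fb_2=\sigma_m^{-1}\fa$, and $\fa\otimes\psi^{pm}$ has $\fb_1=\sigma_m^{-1}\Nm\fa$. Therefore
\begin{equation}\label{lam}
\lambda(\fa\otimes r)=\eta(\Nm\fa)\,\alpha(r),
\end{equation}
where $\alpha:R_G\to\Z_p$ is the linear map with
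\[
\alpha(1)=0,\qquad\alpha(\psi^m)=\omega(m)^{-3},\qquad\alpha(\psi^{pm})=-\omega(m)^{-3}\qquad(p\nmid m).
\]
Note that $\alpha(\sigma_cr)=\omega(c)^{-3}\alpha(r)$.

\subsection{A Bernoulli element}
Put
\[
\beta=\frac1{p^2}\sum_{m=0}^{p^2-1}m^3\psi^m\in R_G\otimes\Q .
\]
For $c$ prime to $p$, define $\ell(c)\in\bF_p$ by $c/\omega(c)\equiv1+p\,\ell(c)\bmod p^2$. Then $\ell$ is a homomorphism on $(\Z/p^2)^\times$, and $\ell(c+p)-\ell(c)=1/c$.

\begin{lemma}\label{bern}
(a) There is $r\in R_G$ with $r\equiv(1-\psi)^3\beta$ modulo $\Q\cdot\reg$.

(b) For every integer $c$ prime to $p$ we have $c^3\sigma_c\beta-\beta\in R_G$, and
\[
\alpha(c^3\sigma_c\beta-\beta)\equiv-3\ell(c)\bmod p .
\]
\end{lemma}

\begin{proof}
Modulo $\Z$, the coefficient $m^3/p^2$ depends only on $m\bmod p^2$. Its third difference is the constant $6/p^2$, which proves (a). The first assertion of (b) follows by comparing the coefficients of $\psi^{cm}$.

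As $m$ runs over $(\Z/p^2)^\times$, the quotient $m/\omega(m)$ takes each value $1+ps$ exactly $p-1$ times. So
\[
p^2\alpha(\beta)\equiv(p-1)\sum_{s=0}^{p-1}(1+3ps)\equiv-p\bmod p^2 .
\]
Finally $\alpha(c^3\sigma_c\beta-\beta)=(c^3\omega(c)^{-3}-1)\,\alpha(\beta)$.
\end{proof}

We index the eight vertices of a cube by $v=(v_1,v_2,v_3)\in\{0,1\}^3$, and put $|v|=v_1+v_2+v_3$ and
\[
m(v)=1+pv_1+v_2+v_3 .
\]
This is prime to $p$. Choose integers $n(v)$ with $n(v)m(v)\equiv1\bmod p^2$, write $\sigma_v=\sigma_{n(v)}$, and define
\[
\nu=\sum_v(-1)^{|v|}\,n(v)^3\sigma_v\beta .
\]
Since $\sum_v(-1)^{|v|}=0$, Lemma \ref{bern} shows that $\nu\in R_G$ and that
\begin{equation}\label{anu}
\alpha(\nu)\equiv3\sum_v(-1)^{|v|}\ell(m(v))\equiv-3\Big(1-\frac22+\frac13\Big)\equiv-1\bmod p .
\end{equation}

\subsection{An auxiliary scheme}
Let $G$ act linearly on $\bP^1_K$, with cotangent characters $\psi$ at $0$ and $\psi^{-1}$ at $\infty$, and let it act diagonally on $V=(\bP^1_K)^3$. The action is free outside eight fixed points. We index these by $v$, with $v_i=1$ corresponding to $\infty$, and write $T_v^*$ for the cotangent space at $v$. In the next statement $V$ is regarded as a scheme over $\Q$.

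\begin{proposition}\label{amb}
There is an integral $G$-scheme $Y$ of dimension $25$, projective and flat over $\Z$, with the following properties.

(i) There are a reduced closed subscheme $Z$, finite over $\Z$, and an affine open set $U$, both $G$-stable, with $Y'\subset Z\subset U$.

(ii) There is a point $z\in Z_\Q$ with residue field $K$, on which $G$ acts trivially, such that $Y_\Q$ is smooth at $z$.

(iii) There is a finite $G$-morphism $i:V\to Y_\Q$ such that $i^{-1}(Z)$ consists of the eight points $v$. Each $v$ maps to $z$, and $i$ induces $\sigma_v^{-1}$ on residue fields.

(iv) The cotangent space of $Y_\Q$ at $z$ maps bijectively to $\bigoplus_vT_v^*$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a target with finite fixed locus.} Let $\Pi=(\bP_\Z^{p-1})^p$ have coordinates $x_h$ ($h\in G$), each coset of $\langle\tau\rangle$ supplying the coordinates of one factor. Let $G$ act by translating the indices. Then $\tau$ permutes the coordinates of each factor cyclically. Its fixed scheme is $Z_0=(\mu_p)^p$, which is finite over $\Z$ and lies in the torus $T$ where no $x_h$ vanishes. Every non-trivial subgroup of $G$ contains $\tau$, so the action is free outside $Z_0$.

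\textbf{Step 2: mapping $V$ to the target.} The $G$-line bundle $\O(a\cdot\infty)$ on $\bP^1$ has fibres $1$ and $\psi^a$ at $0$ and $\infty$. So $V$ has a $G$-line bundle $\mathcal L$ with fibre $\psi^{m(v)}$ at each $v$. We may take it so ample that its sections can be prescribed at any $p$ distinct points, and to first order at the eight points $v$.

Fix a geometric point $x$ which is not one of the $v$. The sections $s$ for which $((\tau^js)(x))_j$ is zero or an eigenvector of the cyclic shift form a finite union of subspaces of codimension $p-1>\dim V$. Hence for general $s$ the translates $h(s)$ define a $G$-morphism $V\to\Pi$ under which exactly the points $v$ go to $Z_0$. It is finite because $\mathcal L$ is ample.

Make $\Omega=\bigoplus_vT_v^*$ into a $K$-vector space of dimension $24$, by letting $K$ act on $T_v^*$ through $\sigma_v^{-1}$. Since $\tau-1$ is invertible on $\Omega$, the element $d\log(\tau s/s)\in\Omega$ takes all values as $s$ varies. We can therefore choose general sections $s_1,\dots,s_{24}$ for which these elements form a basis of $\Omega$. They define a finite $G$-morphism $V\to\Pi^{24}$. Let $V^\circ$ be the inverse image of $T^{24}$; it is affine.

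\textbf{Step 3: gluing the fixed points.} Let $\overline A\subset\O(V^\circ)$ be the ring of functions $f$ for which $\sigma_v(f(v))$ is independent of $v$. It is a $G$-stable finitely generated $\Q$-algebra. In $\overline V=\Spec\overline A$ the eight points become one point $z$, with residue field $K$ and cotangent space $\Omega$. The function $h(s_j)/s_j$ has value $\psi(h)^{m(v)}$ at $v$. So it is a unit of $\overline A$, with value $\psi(h)$ at $z$. In particular $\overline V$ maps to $T^{24}$, and this map is unramified at $z$ by the choice of the $s_j$.

\textbf{Step 4: a smooth thickening.} Let $E\subset\overline A$ be a finite dimensional $G$-stable $\Q$-subspace which generates $\overline A$. Let $\mathbb T=\mathbb G_m^G/\mathbb G_m$, with coordinates $c_h=x_h/x_1$. Using $c_h\mapsto h(s_1)/s_1$, we obtain a closed $G$-immersion of $\overline V$ in the smooth $\Q$-scheme
\[
\mathbb T\times T^{24}\times\Spec(\operatorname{Sym}E).
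\]
Let $(A_z,\fm)$ be the local ring of this scheme at $z$, and let $\mathfrak j$ be the ideal of $\overline V$. The image of $\mathfrak j$ in $\fm/\fm^2$ has a $K$-basis of eigenvectors for $G$. Suppose that $f\in\mathfrak j$ lifts one of them, with character $\psi^a$. Then
\[
f'=\frac1{p^2}\sum_{h\in G}c_h^{-a}\,h(f)\in\mathfrak j
\]
lifts the same vector, and $h(f')=c_h^af'$. These elements $f'$ generate a $G$-stable ideal, and the quotient of $A_z$ by it is regular with cotangent space $\Omega$. So there is a $G$-stable subvariety $Y_0\supset\overline V$, of dimension $24$, which is smooth at $z$. The map $Y_0\to T^{24}$ is unramified at $z$.

\textbf{Step 5: the integral model.} Let $Y$ be the normalization of the closure of the image of $Y_0$ in $\Pi^{24}$, taken in the function field of $Y_0$. It is finite over $\Pi^{24}$. By Zariski's main theorem, a neighbourhood of $z$ in $Y_0$ is open in $Y_\Q$. Let $U$ and $Z$ be the inverse images of $T^{24}$ and $Z_0^{24}$, the latter with its reduced structure. The map from a neighbourhood of the points $v$ to $Y$ extends to all of $V$, since $V$ is normal and $Y\to\Pi^{24}$ is finite. Properties (i)--(iv) follow from the construction.
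\end{proof}

Let $\tilde z\subset Z$ be the closure of $z$. Choose an integer $M$, divisible by $p^2$, such that over $\Z[1/M]$ the following hold: $\tilde z$ is $\Spec\O_K[1/M]$ and is open in $Z$; the scheme $Y$ is smooth along $\tilde z$; and $i$ extends to a finite morphism on $(\bP^1)^3$ over $\O_K[1/M]$ which still satisfies (iii) and (iv).

The ring $\O(Z)$ is the product of an order in a product of number fields, one of which is $K$, and of some finite fields. We also require that it contain the ideal $(M/p^2)\O_K$ of the factor $K$, extended by zero on the other factors.

\subsection{The choice of primes}
Let $\mathcal H$ be the ray class group of $K$ modulo $M$. The map $\eta\circ\Nm$ is defined on $\mathcal H$. It is non-zero: otherwise, by class field theory, $\eta$ would factor through $\Gal(K/k)$, on which $\Delta$ acts trivially. So there is $\xi\in\mathcal H$ of $p$-power order, lying in the $\omega^3$-eigenspace for the subgroup of $\Delta$ of order $p-1$, with $\eta(\Nm\xi)\ne0$.

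By Chebotarev's theorem we can choose primes $\fa$ and $\fq$ of degree one, lying over distinct rational primes $l$ and $q$ which do not divide $M$, with
\[
[\fa]=\xi,\qquad[\fq]=\big(\sigma_{1+p}-(1+p)^3\big)\xi .
\]
Let $\mathcal H_q$ be the quotient of $\mathcal H$ by the classes of the primes above $q$.

\begin{lemma}\label{primes}
We have $\lambda(\Cl_q)=0$. In $\mathcal H_q$ we have $\sigma_c\xi=c^3\xi$ for every integer $c$ prime to $p$.
\end{lemma}

\begin{proof}
Since $\sigma_{1+p}$ acts trivially on $k$, we have $\eta(\Nm\fq)=(1-(1+p)^3)\,\eta(\Nm\xi)=0$. The same holds for the conjugates of $\fq$, which gives the first statement.

In $\mathcal H_q$ we have $\sigma_{1+p}\xi=(1+p)^3\xi$. Applying this $p$ times shows that $p^2\xi=0$. The second statement follows, because $\sigma_{1+p}$ and the subgroup of order $p-1$ generate $\Delta$.
\end{proof}

\subsection{A virtual sheaf}
Let $\E$ be the external product of three copies of $\O(-\infty)$ on $(\bP^1)^3$. It has no cohomology. With $r$ as in Lemma \ref{bern}, consider the virtual $G$-sheaf
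\[
y=i_*\big(\E\otimes r\otimes\O_K/\fa\big)-\tilde z_*(\fa\otimes\nu)
\]
on $Y$. It is supported in the fibre over $l$. By (\ref{lam}) and (\ref{anu}),
\begin{equation}\label{nonzero}
\lambda(\chi(y))=-\lambda(\fa\otimes\nu)=\eta(\Nm\xi)\ne0 .
\end{equation}

The support of $y$ meets $Z$ only at points of $\tilde z$, where $Y$ is regular. So we can choose a $G$-stable affine open set $\Spec A\subset U[1/q]$, containing $Z[1/q]$, on which the support of $y$ lies in the regular locus. For this we invert an invariant function which is $1$ on $Z[1/q]$ and vanishes on the remaining points of the support.

Let $A\circ G$ be the twisted group ring. The modules which make up $y$ have finite projective dimension over $A$. They are killed by $l\ne p$, so they are direct summands of induced modules, and they have finite projective dimension over $A\circ G$. Thus $y$ defines a class in $\Kr_0(A\circ G)$.

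\begin{lemma}\label{vanish}
The image of $y$ in $\Kr_0(\O(Z)[1/q]\circ G)$ is zero.
\end{lemma}

\begin{proof}
The derived restriction of $y$ to $Z$ has finite cohomology, supported on $\tilde z$ and away from $M$. We first compute it in the Grothendieck group of such modules, which is $\Div^M\otimes R_G$; here $\Div^M$ is the group of divisors of $K$ prime to $M$.

Put $\Lambda_v=\sum_j(-1)^j\wedge^jT_v^*$ and $\Lambda=\prod_v\sigma_v\Lambda_v$. By (iii) and (iv), after completion along $\tilde z$ the map $i$ becomes a sum of eight regular immersions. The one belonging to $v$ has conormal representation $\bigoplus_{v'\ne v}\sigma_{v'}T^*_{v'}$. The Koszul complex therefore gives
\[
y|_Z=\sum_v\sigma_v\fa\otimes\kappa_v-\fa\otimes\nu\Lambda,\qquad\kappa_v=\sigma_v(r\,\E_v)\prod_{v'\ne v}\sigma_{v'}\Lambda_{v'},
\]
where $\E_v$ is the fibre of $\E$ at $v$.

In the ring $(R_G\otimes\Q)/\Q\reg$ the elements $\Lambda_v$ are invertible, and we have
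\[
\frac1{1-\psi}=-\frac{\psi^{-1}}{1-\psi^{-1}},\qquad\text{so that}\qquad\frac{\E_v}{\Lambda_v}=\frac{(-1)^{|v|}}{(1-\psi)^3}.
\]
In that ring, therefore, $\kappa_v=(-1)^{|v|}\sigma_v(\beta)\Lambda$ and $\sum_vn(v)^3\kappa_v=\nu\Lambda$. Both sides of the last equation have degree zero, so it holds in $R_G$. Hence
\[
y|_Z=\sum_v\big(\sigma_v\fa-n(v)^3\fa\big)\otimes\kappa_v .
\]

By Lemma \ref{primes}, each divisor in brackets is a combination of primes above $q$ and of principal divisors $(u)$, with $u\in\O_K$ and $u\equiv1\bmod M$. The primes above $q$ contribute nothing once $q$ is inverted. It remains to consider a module $(\O_K/u)\otimes\psi^m$.

Let $\epsilon_m\in p^{-2}\O_K[G]$ be the idempotent of $\psi^m$. By the choice of $M$, the element $1+(u-1)\epsilon_m$, extended by $1$ on the other components of $Z$, lies in $\O(Z)\circ G$. It is a unit at the primes dividing $M$, with inverse $1+(u^{-1}-1)\epsilon_m$. Right multiplication by it is an injective endomorphism of $\O(Z)\circ G$ with cokernel $(\O_K/u)\otimes\psi^m$. So this module has class zero.
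\end{proof}

\subsection{Proof of Theorem \ref{C}}
Call a coherent $G$-sheaf on $Y$ \emph{admissible} if its support does not meet $Z[1/q]$. Such a sheaf lives on a closed subscheme of dimension at most $24$ on which $G$ acts freely outside the fibre over $q$, and hence tamely. We claim that $\lambda(\chi(\F))\ne0$ for some admissible $\F$.

Suppose not. Let $D$ be a finitely generated $A\circ G$-module which is cohomologically trivial for $G$, and extend it to a coherent $G$-sheaf $\overline D$ on $Y$. The action is tame outside $\Spec A$. So the direct image of $\overline D$ on $Y/G$ has cohomologically trivial stalks, and $\RG(Y,\overline D)$ is perfect over $\Z[G]$ by [C].

Any two extensions receive maps from a third, with admissible kernels and cokernels. So $\lambda(D):=\lambda(\chi(\overline D))$ is well defined. It is additive, because short exact sequences can be extended. It is zero if $D$ is supported away from $Z[1/q]$, because $\overline D$ can then be taken admissible.

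Write $y=[P_1]-[P_2]$ with $P_1$ and $P_2$ projective over $A\circ G$. By Lemma \ref{vanish}, after adding a free module to both, they become isomorphic on $Z[1/q]$. By projectivity this isomorphism lifts to a map $P_1\to P_2$. By Nakayama's lemma the lift is an isomorphism near $Z[1/q]$. Its kernel and cokernel are thus supported away from $Z[1/q]$, and in particular they are cohomologically trivial. Hence $\lambda(\chi(y))=\lambda(P_1)-\lambda(P_2)=0$. This contradicts (\ref{nonzero}), and the claim follows.

Now choose an admissible $\F$ with $\lambda(\chi(\F))\ne0$ whose support has least dimension. By d\'evissage we may assume that $\F$ is a sheaf on a reduced scheme $X_0$ whose components are permuted transitively by $G$.

The scheme $X_0$ is not contained in the fibre over $q$, since $\lambda(\Cl_q)=0$. Suppose that it is contained in the fibre over another prime $l'$. Then $G$ acts freely on it, and the Euler characteristic in $\Kr_0(\bF_{l'}[G])$ is a multiple of $[\bF_{l'}[G]]$. For $l'=p$ this holds because $\bF_p[G]$ is local. For $l'\ne p$ it holds because $\varepsilon$ kills the class, by Lemma \ref{nil}. Such a class is zero in $\Cl(\Z[G])$, a contradiction. So $X_0$ is flat over $\Z$, and $G$ acts freely at its generic points.

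Let $X$ be the normalization of $X_0$. Generically $\F$ is isomorphic to a direct sum of copies of $\O_X$. The minimality of the dimension therefore gives $\lambda(\chi(X,\O_X))\ne0$. The scheme $X$ is normal, projective and flat, of dimension at most $24$, and $X'$ lies over $q$. Taking the product with a projective space on which $G$ acts trivially raises the dimension to $D$ without changing $\chi(X,\O_X)$. Since $\lambda(\Cl_q)=0$, this proves the theorem. \qed

\section{Appendix: Topological cyclic homology}

We prove Theorem \ref{basis}, using the notation of Section \ref{s3}. We write $\TC$ for $p$-completed topological cyclic homology.

Let $\D$ be a small idempotent complete $\Z$-linear stable $\infty$-category with an action of $G$, and let $\D_G$ be its category of homotopy orbits. Concretely, $\D_G$ consists of the compact $G$-equivariant objects in the ind-completion of $\D$. For example $\Perf(R)_G=\Perf(R[G])$. Put
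\[
\mathbf T(\D)=\varinjlim_W\TC(\D\otimes W),\qquad\mathbf T_G(\D)=\varinjlim_W\big(\TC(\D\otimes W)_{hG}\big)^\wedge_p .
\]
The functor $\D\to\D_G$ induces an assembly map $\mathbf T_G(\D)\to\mathbf T(\D_G)$. Using this map and the cyclotomic trace, we form the homotopy pullback
\[
\mathbf P_G(\D)=\Kr(\D_G)\times_{\mathbf T(\D_G)}\mathbf T_G(\D).
\]
It is natural for equivariant exact $\Z$-linear functors. It takes a cofibre sequence of such functors to a sum, since each of its three terms does.

\begin{lemma}\label{codesc}
If $G$ acts tamely on a projective $R$-scheme $X$, then the map $\mathbf P_G(\Perf X)\to\Kr(\Perf(X)_G)$ is an equivalence.
\end{lemma}

\begin{proof}
We must show that the assembly map is an equivalence. Since $G$ is a $p$-group, it acts freely on $X_W=X\otimes W$. So $\Perf(X_W)_G=\Perf(X_W/G)$, and the assembly map is induced by direct image. By Mayer--Vietoris on $X_W/G$ it suffices to treat a $G$-Galois extension $A\to B$ of commutative rings.By \'etale base change [GH] we have $\THH_*(B)=B\otimes_A\THH_*(A)$. The transfer to $\THH_*(A)$ is $\THH_*(A)$-linear, and is the trace in degree zero. Now $B$ is a projective $A[G]$-module, and the trace identifies its coinvariants with $A$. The homotopy orbit spectral sequence therefore shows that
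\[
\THH(B)_{hG}\to\THH(A)
\]
is an equivalence of cyclotomic spectra. The functor $\TC/p$ commutes with colimits of connective cyclotomic spectra [CMM, \S2.2], and the lemma follows.
\end{proof}

\begin{lemma}\label{pizero}
There is a natural isomorphism $\B(R[G])\cong\pi_0\mathbf P_G(\Perf R)$.
\end{lemma}

\begin{proof}
Let $A$ be $R_W$ or $R_W[G]$. It is a local ring, finite over $\Z_p$, with residue field $\kappa=W/p$. We use the following facts.

The spectrum $\TC(\kappa)$ has $\pi_0=\Z_p$, $\pi_{-1}=H^1(\kappa,\Z_p)$ and no other homotopy, and $\TC(A)$ is the limit of the $\TC(A/p^j)$ [HM]. The fibre of $\TC(A/p^j)\to\TC(\kappa)$ is the corresponding relative $\Kr$-theory [Mc], whose homotopy groups are finite. Finally $\Kr_1(A)=\varprojlim\Kr_1(A/p^j)$ [CPT3, Theorem 1.2].

It follows that $\TC_i(A)=0$ for $i<-1$, and that
\[
\TC_{-1}(A)=H^1(\kappa,\Z_p),\qquad\TC_0(A)=\Z_p\cdot[A],\qquad\TC_1(A)=\Kr_1(A)\otimes\Z_{(p)} .
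\]
The transition maps on $H^1(\kappa,\Z_p)\cong\Z_p$ are multiplication by the degree. So in the colimit over $W$, the group $\pi_{-1}$ becomes a $\Q$-vector space.

For the trivial action we have $\mathbf T_G(R)=\mathbf T(R)\wedge BG_+$. By the above, $\mathbf T(R)\to\mathbf T_G(R)$ is bijective on $\pi_i$ for $i\le0$, and its cokernel on $\pi_1$ is $H_1(G,\Z_p)=G^{\rm ab}$. So the assembly map is bijective on $\pi_i$ for $i\le0$. Its image in $\pi_1$ is generated by the groups $R_W^\times$ and by $G$, and its cokernel there is $\Wh(R)$. We obtain an exact sequence
\[
\Kr_1(R[G])\to\Wh(R)\to\pi_0\mathbf P_G(\Perf R)\to\Kr_0(R[G])\to0 .
\]

A based module $(M,b)$ of rank $s$ defines a point of $\mathbf P_G(\Perf R)$. It consists of $[M]$, of the image of $[R^s]$ under $\mathbf T(R)\to\mathbf T_G(R)$, and of the path in $\mathbf T(R[G])$ given by $b$. This gives a homomorphism from $\B(R[G])$ which maps (\ref{seqB}) to the sequence above, and the five lemma applies.
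\end{proof}

\noindent\textit{Proof of Theorem \ref{basis}.} Because the action is tame, the functor of $G$-invariant direct images to $X/G$ is exact on quasi-coherent $G$-sheaves. Hence $\O_X$ is compact as an equivariant object, and so lies in $\Perf(X)_G$. By Lemma \ref{codesc} its class lifts uniquely to an element
\[
\mathbf 1\in\pi_0\mathbf P_G(\Perf X).
\]
Since $R$ is regular, a coherent $G$-sheaf $\F$ defines an equivariant functor
\[
\Phi_\F:\Perf(X)\to\Perf(R),\qquad E\mapsto\RG(X,E\otimes^{\rm L}\F).
\]
On orbits it sends $\O_X$ to the complex of $R[G]$-modules $\RG(X,\F)$. Using Lemma \ref{pizero}, we define
\[
\chi^b(\F)=(\Phi_\F)_*\mathbf 1\in\B(R[G]).
\]
An exact sequence of sheaves gives a cofibre sequence of functors, so $\chi^b$ is additive.

Each of the three operations in the theorem is induced by an equivariant functor. Extension of scalars comes from $\otimes\,\O_K$. The action of $\psi$ comes from the identity functor of $\Perf(\O_K)$ with its equivariant structure twisted by $\psi^{-1}$; composing it with $\Phi_\F$ gives $\Phi_{\F\otimes\psi^{-1}}$. Restriction to $H$ comes from the diagonal $\D\to\prod_{G/H}\D$, together with the identification $\mathbf P_G(\prod_{G/H}\D)=\mathbf P_H(\D)$.

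The functors for extension and restriction commute with $\Phi_\F$. They preserve $\mathbf 1$, since $\mathbf 1$ is determined by its image in $\Kr_0$. The map $\mathbf T(\D)\to\mathbf T_G(\D)$ is natural, so on based modules all three functors induce the operations described in Section \ref{s3}. This proves the three compatibilities.

Finally, suppose that the support of $\F$ misses the fibre over $p$. Then $\Phi_\F$ factors through the category $\D$ of complexes whose cohomology is finite of order prime to $p$. We have $\D\otimes W=0$, so $\mathbf P_G(\D)=\Kr(\D_G)$. The map from $\Kr_0(\D_G)$ to $\B(R[G])$ sends the class of a finite module $M/M'$ to $(M,b)-(M',b)$. This gives the last assertion. \qed

\end{document}
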